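# On Euler numbers and Euler polynomials modulo primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E_n$ and $E_n(x)$ denote the Euler numbers and the Euler polynomials. A prime $p>3$ dividing $E_{p-3}$ is called a Vandiver prime. We show that a positive proportion of all primes are not Vandiver primes. More generally, for any rational number $r$ we have
$$E_{p-3}\not\equiv r\pmod p$$
for a set of primes of lower density at least $1/110$; thus the finite analogue of Catalan's constant is irrational. We also obtain a result for all weights: if the denominator of $\alpha\in\mathbb Q$ is large in terms of $K$ and $n$, then every nonzero integer polynomial of degree at most $n$ in
$$E_{p-3}(\alpha),\ E_{p-5}(\alpha),\ \ldots,\ E_{p-2K-1}(\alpha)$$
is nonzero modulo $p$ for a positive proportion of primes $p$. A similar theorem holds for Bernoulli polynomials.

2020 *Mathematics Subject Classification*: Primary 11B68; Secondary 11A07, 11J72, 11M32.

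## 1. Introduction

The Euler polynomials and the Euler numbers are given by
$$\sum_{n=0}^\infty E_n(x)\frac{t^n}{n!}=\frac{2e^{xt}}{e^t+1}\quad\text{and}\quad E_n=2^nE_n\Big(\frac12\Big).$$
Thus $E_0=1$, $E_2=-1$, $E_4=5$, and $E_n=0$ for odd $n$. The behaviour of these integers at the prime $2$ is governed by Stern's congruence [St]
$$E_{2n+2^s}\equiv E_{2n}+2^s\pmod{2^{s+1}}.$$
Pan and Sun [PS] lifted this congruence to polynomials in $q$, and did the same for Carlitz's theorem on the power of $2$ dividing a Salié number.

Much less is known at an odd prime $p$. By Kummer's congruence, the residues of $E_2,E_4,\ldots$ modulo $p$ repeat after $E_{p-1}$, and $E_{p-1}\equiv1-(-1)^{(p-1)/2}\pmod p$. The preceding residue, that of $E_{p-3}$, is already mysterious. In 1940 Vandiver [V] proved the first case of Fermat's last theorem for every exponent $p\nmid E_{p-3}$, and the primes $p>3$ dividing $E_{p-3}$ now bear his name. Booker, Hathi, Mossinghoff and Trudgian [BHMT] found that there are exactly eight Vandiver primes below $10^{11}$, the first two being $149$ and $241$. Nevertheless, as far as we know, it has not been excluded that every large prime is a Vandiver prime.

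Such questions are conveniently phrased in the ring
$$\mathcal A=\prod_p\mathbb Z/p\mathbb Z\Big/\bigoplus_p\mathbb Z/p\mathbb Z,$$
which contains $\mathbb Q$ (see [KZ]). Here $(B_{p-k}/k)_p$ plays the role of $\zeta(k)$, where $B_n$ is the $n$th Bernoulli number, and $(E_{p-3}/2)_p$ plays the role of Catalan's constant. Recently Matsusaka [M] introduced a determinant method and proved that $(B_{p-3})_p$ and $(B_{p-5})_p$ are not both zero. With this method Bachmann [B] showed that $p\nmid B_{p-3}$ for infinitely many $p$, and that there are infinitely many non-Wieferich primes. For Euler numbers, Matsusaka and Seki [MS] proved that $(E_{(p-1)/2})_p$ is transcendental. Their proof uses the relation of this element to class numbers, and does not apply to $E_{p-3}$.

A rational number is *$p$-integral* if $p$ does not divide its denominator. For such a number $\alpha$, we write $\langle\alpha\rangle_p$ for its least nonnegative residue modulo $p$. The *lower density* of a set $\mathcal P$ of primes is
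$$\liminf_{x\to\infty}\frac{|\{p\le x:\ p\in\mathcal P\}|}{\pi(x)}.$$
In statements about densities we ignore the finitely many primes at which a congruence is undefined.

**Theorem 1.1.** *Let $r\in\mathbb Q$. Then the primes $p$ with*
$$E_{p-3}\not\equiv r\pmod p$$
*have lower density at least $1/110$. In particular, there are infinitely many non-Vandiver primes, and $(E_{p-3})_p\in\mathcal A$ is irrational.*

**Corollary 1.1.** *Let $\chi$ be the nontrivial character modulo $4$, and let $\omega$ be the Teichmüller character modulo $p$. For a set of primes $p$ of lower density at least $1/110$, both of the following hold.*

(i) *The $p$-adic Catalan constant $L_p(2,\chi\omega^{-1})$ is a $p$-adic unit, and hence nonzero.*

(ii) *The congruence*
$$\sum_{k=0}^{(p-1)/2}\binom{2k}k^2 16^{-k}\equiv(-1)^{(p-1)/2}\pmod{p^2}$$
*does not hold modulo $p^3$.*

*Proof.* Let $p>3$. By [W, Theorem 5.11 and Corollary 5.13],
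$$2L_p(2,\chi\omega^{-1})\equiv2L_p(3-p,\chi\omega^{-1})=(1-\chi(p)p^{p-3})E_{p-3}\equiv E_{p-3}\pmod p.$$
Z.-W. Sun [Su] proved that the sum in (ii) is congruent to $(-1)^{(p-1)/2}+p^2E_{p-3}$ modulo $p^3$. Now apply Theorem 1.1 with $r=0$. $\square$

The results of [M] and [B], like Theorem 1.1, concern small weights. Our next theorem has no restriction on the weight, and it excludes nonlinear relations as well. In exchange, the point $1/2$ is replaced by a rational point with large denominator.

**Theorem 1.2.** *For any positive integers $K$ and $n$ there is a constant $d_0$ with the following property. If $\alpha\in\mathbb Q$ has denominator at least $d_0$, and $F\in\mathbb Z[X_1,\ldots,X_K]$ is a nonzero polynomial of total degree at most $n$, then the primes $p$ with*
$$F\big(E_{p-3}(\alpha),E_{p-5}(\alpha),\ldots,E_{p-2K-1}(\alpha)\big)\not\equiv0\pmod p$$
*have positive lower density.*

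In particular, for each odd $k\ge3$, the element $(E_{p-k}(\alpha))_p$ is irrational for all but finitely many rational $\alpha\in(0,1)$.

The Bernoulli polynomials are given by
$$\sum_{n=0}^\infty B_n(x)\frac{t^n}{n!}=\frac{te^{xt}}{e^t-1},$$
and $B_n=B_n(0)$. The differences $B_{p-k}(\alpha)-B_{p-k}$ are the finite analogues of $\zeta(k,\alpha)-\zeta(k)$, where $\zeta(s,\alpha)$ is the Hurwitz zeta function.

**Theorem 1.3.** *Theorem 1.2 remains true with the $K$ numbers*
$$B_{p-k}(\alpha)-B_{p-k}\qquad(k=1,\ldots,K)$$
*in place of $E_{p-3}(\alpha),\ldots,E_{p-2K-1}(\alpha)$.*

We prove Theorem 1.1 in Section 2, following the strategy of Matsusaka and Bachmann. One constructs a rational matrix which has small rank modulo many primes, and shows that it is invertible by reducing it modulo one further prime. Bachmann's argument for $B_{p-3}$ rests on a sum of only $p/12$ terms, whereas the sum for $E_{p-3}$ has $p/4$ or $3p/4$ terms, according to the class of $p$ modulo $4$. We make up for this with a different matrix, whose summation range is shortened for all primes at once, and with a prime-by-prime count of its denominators.

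Theorems 1.2 and 1.3 require another method. In Section 3 we establish an auxiliary theorem, a counterpart in $\mathcal A$ of Galochkin's theorem [G] on values of $G$-functions. The two theorems are deduced from it in Section 4.

## 2. Proof of Theorem 1.1

Fix $r\in\mathbb Q$. Let $m\ge4$ be an integer and put $I=\{1,\ldots,3m\}$. We write $\nu_p$ for the $p$-adic valuation. For $k\in\{1,2\}$ and $n\ge0$ set $h_k(n)=\sum_{0<j\le n}j^{-k}$, and define $g_k:\mathbb Z\to\mathbb Q$ by
$$g_k(0)=0,\qquad g_k(j)-g_k(j-1)=\Big(j-\frac14\Big)^{-k}\quad(j\in\mathbb Z).$$

For a prime $p>3$ put
$$\ell=\Big\langle-\frac14\Big\rangle_p=\begin{cases}(p-1)/4&\text{if }p\equiv1\pmod4,\\(3p-1)/4&\text{if }p\equiv3\pmod4.\end{cases}$$
Since $j-1/4\equiv j+\ell\pmod p$, the number $g_k(n-\ell)$ is $p$-integral for $0\le n<p$, and
$$g_k(n-\ell)\equiv h_k(n)-h_k(\ell)\pmod p.\tag{2.1}$$
The classical identity $B_n(3/4)=n4^{-n}E_{n-1}$ for odd $n$ gives the following form of a congruence of E. Lehmer [L]:
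$$h_2(\ell)\equiv\sum_{j=1}^{\ell}j^{p-3}=\frac{B_{p-2}(\ell+1)}{p-2}\equiv\frac{B_{p-2}(3/4)}{p-2}\equiv4E_{p-3}\pmod p.\tag{2.2}$$

Given integers $a\ge3m$ and $b$, put
$$f_k(u)=g_k(b-u)-h_k(a-u)\qquad(u\in I).$$
Let $M(a,b)$ be the symmetric matrix, indexed by $I\times I$, with entries
$$M(a,b)_{uv}=\begin{cases}\dfrac{f_1(u)-f_1(v)}{u-v}&\text{if }u\ne v,\\[2mm] f_2(u)+4r&\text{if }u=v.\end{cases}$$
We shall study the determinant of
$$M=M(4m,m).$$
For $t\in\mathbb Q\setminus I$, let $\mathbf w(t)$ be the column vector $(1/(t-u))_{u\in I}$, and put $P(t)=\mathbf w(t)\mathbf w(t)^{\mathsf T}$.

**Lemma 2.1.** (i) *We have*
$$M(a,b)-M(a,b-1)=P\Big(b-\frac14\Big)\quad\text{and}\quad M(a+1,b)-M(a,b)=-P(a+1).$$

(ii) *Let $p$ be a prime with $E_{p-3}\equiv r\pmod p$, and let $3m\le a\le p$. Then all entries of $M(a,a-\ell)$ are $p$-integral and congruent to $0$ modulo $p$.*

*Proof.* Replacing $b-1$ by $b$ adds $(b-1/4-u)^{-k}$ to $f_k(u)$. Replacing $a$ by $a+1$ subtracts $(a+1-u)^{-k}$. So (i) follows from
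$$\frac1{u-v}\Big(\frac1{t-u}-\frac1{t-v}\Big)=\frac1{(t-u)(t-v)}.$$

In (ii) we have $0\le a-u<p$ for every $u\in I$. Hence (2.1) gives $f_k(u)\equiv-h_k(\ell)\pmod p$, independently of $u$. As $|u-v|<p$, the off-diagonal entries vanish modulo $p$. The diagonal entries vanish by (2.2). $\square$

Suppose that $p>3m$, and put $a=\min\{p,4m\}$. By Lemma 2.1(i),
$$M=M(a,a-\ell)-\sum_{a<t\le4m}P(t)\pm\sum_{j\in\mathcal J}P\Big(j-\frac14\Big),\tag{2.3}$$
where $\mathcal J$ is the set of integers $j$ with
$$\min\{m,a-\ell\}<j\le\max\{m,a-\ell\},$$
and the sign is that of $\ell+m-a$. The two sums together have
$$R_p=4m-a+|\ell+m-a|\tag{2.4}$$
terms.

For any prime $p>3$, call $u\in I$ *good* if
$$4m-p<u\le p\quad\text{and}\quad0\le\ell+m-u<p,\tag{2.5}$$
and *bad* otherwise. Let $b_p$ be the number of bad elements of $I$.

**Lemma 2.2.** *Let $p>\sqrt{8m}$ be a prime for which $r$ is $p$-integral. Then*
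$$\nu_p(\det M)\ge-2b_p.\tag{2.6}$$
*If moreover $p>3m$ and $E_{p-3}\equiv r\pmod p$, then*
$$\nu_p(\det M)\ge\max\{3m-R_p,0\}-2b_p.\tag{2.7}$$

*Proof.* Let $\Delta$ be the diagonal matrix whose $u$th entry is $1$ for good $u$ and $p$ for bad $u$. Then $\det(\Delta M\Delta)=p^{2b_p}\det M$.

The number $f_k(u)=g_k(m-u)-h_k(4m-u)$ is a sum of terms $\pm(4/j)^k$ and $-1/j^k$ with integers $0<|j|<8m<p^2$. Hence $\nu_p(f_k(u))\ge-k$. Also $\nu_p(u-v)\le1$ for distinct $u,v\in I$. Thus every entry of $M$ has valuation at least $-2$.

Suppose that $u$ is good. By (2.1) and (2.5), both $f_1(u)$ and $f_2(u)$ are $p$-integral. No other element of $I$ is congruent to $u$ modulo $p$, because $u-p\le0$ and $u+p>4m$. So $M_{uv}$ is $p$-integral if $v$ is good, and has valuation at least $-1$ if $v$ is bad. Therefore $\Delta M\Delta$ is $p$-integral, which proves (2.6).

Now assume the additional hypotheses. We claim that $\Delta\mathbf w(t)$ is $p$-integral for each argument $t$ of $P$ in (2.3).

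If $u$ is bad, then $4(t-u)$ is a nonzero integer of absolute value at most $4(p+4m)+1<p^2$. Hence $p/(t-u)$ is $p$-integral.

Let $u$ be good. For an integer $t\in(a,4m]$ we have $0<t-u\le4m-u<p$. For $t=j-1/4$ with $j\in\mathcal J$ we have $t-u\equiv j+\ell-u\pmod p$. The integer $j+\ell-u$ exceeds the smaller of $\ell+m-u$ and $a-u$, and does not exceed the larger. Both of these lie in $[0,p)$, so $0<j+\ell-u<p$. This proves the claim.

By (2.3) and Lemma 2.1(ii), the reduction of $\Delta M\Delta$ modulo $p$ is a sum of $R_p$ matrices of rank at most one. A $p$-integral matrix of order $3m$ and of rank at most $R_p$ modulo $p$ has a determinant of valuation at least $\max\{3m-R_p,0\}$. This gives (2.7). $\square$

**Lemma 2.3.** *If $p=24m+1$ is a prime with $E_{p-3}\equiv r\pmod p$, then $\det M\ne0$.*

*Proof.* Here $\ell=6m$, $a=4m$ and $\mathcal J=\{-2m+1,\ldots,m\}$. By (2.3) and Lemma 2.1(ii),
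$$M\equiv CC^{\mathsf T}\pmod p,\qquad\text{where }C=\Big(\frac1{t-u}\Big)_{u\in I,\ 4m<t\le7m}.$$
The square matrix $C$ is a Cauchy matrix. Its $6m$ parameters $u$ and $t$ are distinct modulo $p$, so $\det C\not\equiv0\pmod p$. $\square$

To count the contributions of the primes, we define four functions on $(0,\infty)$. Each of them is zero outside the indicated ranges.
$$\beta_1(y)=\begin{cases}3&\text{if }0<y\le12/5,\\6-5y/4&\text{if }12/5<y\le4,\\2-y/4&\text{if }4<y\le8,\end{cases}\qquad
\beta_3(y)=\begin{cases}3&\text{if }0<y\le2,\\7-2y&\text{if }2<y\le3,\\4-y&\text{if }3<y\le4,\end{cases}$$
$$\gamma_1(y)=\begin{cases}y/4&\text{if }3<y\le12,\\6-y/4&\text{if }12<y\le24,\end{cases}\qquad
\gamma_3(y)=\begin{cases}5y/4-2&\text{if }3<y\le4,\\6-3y/4&\text{if }4<y\le8.\end{cases}$$
Their integrals are
$$\int_0^\infty\beta_1=\frac{62}5,\qquad\int_0^\infty\beta_3=\frac{17}2,\qquad\int_0^\infty\gamma_1=\frac{279}8,\qquad\int_0^\infty\gamma_3=\frac{67}8.\tag{2.8}$$

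**Lemma 2.4.** *Let $p>3$ be a prime with $p\equiv c\pmod4$, where $c\in\{1,3\}$, and put $y=p/m$. Then $b_p=m\beta_c(y)+O(1)$, and $b_p=0$ if $p>8m$. If $p>3m$, then*
$$\max\{3m-R_p,0\}=m\gamma_c(y)+O(1).$$
*The implied constants are absolute.*

*Proof.* We have $\ell=cp/4+O(1)$. Up to $O(1)$ elements, the good $u$ are therefore those for which $z=u/m$ satisfies
$$\max\Big\{0,\ 4-y,\ 1-y+\frac{cy}4\Big\}<z<\min\Big\{3,\ y,\ 1+\frac{cy}4\Big\}.$$
In both cases the left side equals $\max\{0,4-y\}$.

For $c=1$ the interval is empty unless $y>12/5$, and then its right end is $\min\{3,1+y/4\}$. For $c=3$ its right end is always $\min\{3,y\}$. Subtracting the length of the interval from $3$ gives $\beta_c(y)$. If $p>8m$, then (2.5) holds for every $u\in I$.

By (2.4), we have $R_p=m|cy/4-3|+O(1)$ for $y\ge4$. For $3<y<4$ we have $a=p$, so $R_p=m(3-y/4)+O(1)$ if $c=1$, and $R_p=m(5-5y/4)+O(1)$ if $c=3$. This gives $\gamma_c(y)$. $\square$

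*Proof of Theorem 1.1.* Let $\mathcal E$ be the set of primes $p>3$ for which $r$ is $p$-integral and $E_{p-3}\not\equiv r\pmod p$. Put
$$\vartheta(x)=\sum_{p\in\mathcal E,\ p\le x}\log p.$$
Implied constants below may depend on $r$.

Suppose that $p_0=24m+1$ is a large prime outside $\mathcal E$. By Lemma 2.3, $\det M$ is a nonzero rational number. The entries of $M$ are $O(\log m)$, so
$$\sum_p\nu_p(\det M)\log p=\log|\det M|\le O(m\log m).\tag{2.9}$$

We now bound the left side from below. For any prime $p$, each entry of $M$ satisfies $\nu_p(M_{uv})\log p\ge-O(\log m)$. Hence the primes $p\le\sqrt{8m}$, together with those dividing the denominator of $r$, contribute at least $-O(m^{3/2}\log m)$. The primes $p>24m$ contribute a nonnegative amount, by (2.6) and Lemma 2.4.

For each remaining prime $p\equiv c\pmod4$ outside $\mathcal E$, Lemmas 2.2 and 2.4 give
$$\nu_p(\det M)\ge m\big(\gamma_c(p/m)-2\beta_c(p/m)\big)-O(1).$$
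For $p\in\mathcal E$ the same bound holds with $3m$ subtracted, since $\gamma_c\le3$.

By (2.8),
$$\frac12\sum_{c\in\{1,3\}}\int_0^\infty(\gamma_c-2\beta_c)=\frac{173}8-\frac{209}{10}=\frac{29}{40}.$$
The prime number theorem for the two odd classes modulo $4$ now yields
$$\sum_p\nu_p(\det M)\log p\ge\Big(\frac{29}{40}-o(1)\Big)m^2-3m\,\vartheta(24m).$$
Comparing this with (2.9), we obtain
$$\vartheta(p_0)\ge\Big(\frac{29}{2880}-o(1)\Big)p_0.\tag{2.10}$$

Finally, suppose that $\vartheta(x)\le x/110$ for arbitrarily large $x$. The sum of $\log p$ over the primes $p\equiv1\pmod{24}$ in $(0.92x,x]$ is $(0.01+o(1))x$. So, for large such $x$, one of these primes lies outside $\mathcal E$. Take it as $p_0$. Then (2.10) gives
$$\vartheta(x)\ge\Big(0.92\cdot\frac{29}{2880}-o(1)\Big)x>\frac x{110},$$
which is a contradiction. Thus, for all large $x$, the set $\mathcal E$ contains more than $x/(110\log x)$ primes up to $x$. $\square$

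*Remark* 2.1. For a large prime $p$ with $E_{p-3}\equiv r\pmod p$, formula (2.3) says that
$$M_{uv}\equiv\sum_{4m<t\le\ell+m}\frac1{(t-u)(t-v)}\pmod p.$$
Thus the lower end of the range $0<t\le\ell$ in (2.2) has been moved to just beyond the poles $u\in I$. This saves $4m$ terms in both classes modulo $4$, and brings in only denominators below $4m$. Moving the upper end costs $m$ terms, but it lowers the denominators coming from $g_k$ from $12m$ to $8m$.

## 3. An Auxiliary Theorem

Fix a positive integer $K$ and a sign $\varepsilon\in\{1,-1\}$. For $j\ge0$ put
$$H_k(j)=\sum_{0<t\le j}\frac{\varepsilon^{j-t}}{t^k}\quad\text{and}\quad\mathbf H(j)=(H_1(j),\ldots,H_K(j)).$$
We abbreviate $(X_1,\ldots,X_K)$ to $\mathbf X$.

**Theorem 3.1.** *For each positive integer $n$ there is a constant $d_0=d_0(K,n)$ with the following property. If $\alpha\in\mathbb Q$ has denominator $d\ge d_0$, and $F\in\mathbb Z[\mathbf X]$ is nonzero of total degree at most $n$, then the primes $p$ with*
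$$F\big(\mathbf H(\langle\alpha\rangle_p)\big)\not\equiv0\pmod p\tag{3.1}$$
*have lower density at least $1/d$.*

Let $\tau$ be the automorphism of $\mathbb Q(x)[\mathbf X]$ given by
$$\tau x=x+1,\qquad\tau X_k=\varepsilon X_k+(x+1)^{-k}.$$
It preserves the total degree in $\mathbf X$. By induction on $t\ge0$,
$$(\tau^t\Phi)(x,\mathbf X)=\Phi\big(x+t,\ \varepsilon^t\mathbf X+\mathbf c_t(x)\big),\tag{3.2}$$
where the $k$th coordinate of $\mathbf c_t(x)$ is $\sum_{i=1}^t\varepsilon^{t-i}(x+i)^{-k}$. In particular, for $\Phi\in\mathbb Q[x,\mathbf X]$ and integers $j\ge0$,
$$(\tau^t\Phi)(j,\mathbf H(j))=\Phi(j+t,\mathbf H(j+t)).\tag{3.3}$$

The proof of the first lemma is a standard argument from the theory of summation (cf. Karr [K]).

**Lemma 3.1.** *Every nonzero $\mathbb Q(x)$-subspace $V$ of $\mathbb Q(x)[\mathbf X]$ with $\tau V\subseteq V$ contains $1$.*

*Proof.* Order the monomials in $\mathbf X$ first by total degree and then lexicographically. Choose a nonzero $f\in V$ with the least possible leading monomial, and with leading coefficient $1$. Let $e$ be its degree. The element $\tau f-\varepsilon^ef$ of $V$ involves only smaller monomials, so it is zero.

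Suppose that $e\ge1$, and let $f_i$ be the homogeneous part of $f$ of degree $i$. Comparing terms of degree $e$ in $\tau f=\varepsilon^ef$, we see that the coefficients of $f_e$ have period $1$, and hence are constant. Comparing terms of degree $e-1$ gives
$$f_{e-1}(x+1,\mathbf X)-\varepsilon f_{e-1}(x,\mathbf X)=-\sum_{k=1}^K\frac1{(x+1)^k}\,\frac{\partial f_e}{\partial X_k}.$$
So every coefficient $y\in\mathbb Q(x)$ of $f_{e-1}$ satisfies
$$y(x+1)-\varepsilon y(x)=-\sum_{k=1}^K\frac{c_k}{(x+1)^k},$$
where $c_k\in\mathbb Q$ is the corresponding coefficient of $\partial f_e/\partial X_k$.

If $y$ had poles in $\mathbb Z$, with $u$ the least and $v$ the greatest, then the left side would have the two distinct poles $u-1$ and $v$. This is impossible. Hence the left side is regular at $-1$, and all the $c_k$ vanish. Thus every partial derivative of $f_e$ is zero, contrary to $e\ge1$. Therefore $e=0$ and $f=1$. $\square$

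In the next two lemmas $\alpha=a/d$ is a fixed fraction in lowest terms, with $d\ge2$.

**Lemma 3.2.** (i) *For $t\in\mathbb Z$ and $0\le i\le D$ we have $d^{2D}\binom{\alpha+t}i\in\mathbb Z$.*

(ii) *Let $U_T$ be the least common multiple of $a+d,a+2d,\ldots,a+Td$. Then*
$$\log U_T\le(2\log d+1+o(1))T\qquad\text{as }T\to\infty.$$

*Proof.* The binomial coefficient in (i) is $p$-integral for $p\nmid d$. For $p\mid d$ its valuation is $-i\nu_p(d)-\nu_p(i!)\ge-2i\nu_p(d)$. This proves (i).

Put $\Pi=\prod_{t=1}^T|a+td|$ and $\Lambda=\operatorname{lcm}(1,\ldots,T)$. If $p\nmid d$, then at least $\lfloor T/p^e\rfloor$ of the factors of $\Pi$ are divisible by $p^e$, and at least one factor is so divisible when $e\le\nu_p(U_T)$. Hence
$$\nu_p(\Pi)\ge\nu_p(T!)+\nu_p(U_T)-\nu_p(\Lambda).$$
If $p\mid d$, then $\nu_p(U_T)=0$ and $\nu_p(T!)\le\nu_p(d^T)$. Consequently $U_T\le d^T\Lambda\Pi/T!$. Now (ii) follows from $\log\Lambda\sim T$ and
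$$\frac{\Pi}{T!}\le d^T\prod_{t=1}^T\Big(1+\frac{|\alpha|}t\Big)=d^Te^{o(T)}.\qquad\square$$

**Lemma 3.3.** *Every prime $p\nmid d$ with $\langle\alpha\rangle_p\le Y$ is at most $dY+|a|$. As $Y\to\infty$,*
$$\sum_{p\nmid d,\ \langle\alpha\rangle_p\le Y}\log p\ge(\log d-o(1))Y.$$

*Proof.* The first assertion holds because $p$ divides the nonzero integer $d\langle\alpha\rangle_p-a$.

Let $0<b<d$ with $\gcd(b,d)=1$. For the primes $p>|a|$ in the reduced class $bp\equiv-a\pmod d$ we have $\langle\alpha\rangle_p=(a+bp)/d$. This is at most $Y$ exactly when $p\le(dY-a)/b$. By the prime number theorem for progressions modulo $d$, the sum in the lemma is asymptotic to
$$Y\,\frac d{\varphi(d)}\sum_{\substack{0<b<d\\\gcd(b,d)=1}}\frac1b.$$
Here $d/\varphi(d)=\sum1/s$, where $s$ runs over the positive integers all of whose prime factors divide $d$. Every positive integer up to $d$ is a product $sb$. So the coefficient of $Y$ is at least $1+1/2+\cdots+1/d>\log d$. $\square$

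We also use Siegel's lemma [Si] in the following form. A system of $J$ homogeneous linear equations in $J'>J$ unknowns, with integer coefficients of absolute value at most $B\ge1$, has a nonzero integer solution bounded in absolute value by $(J'B)^{J/(J'-J)}$.

*Proof of Theorem 3.1.* Put
$$L=8nK,\qquad N=\binom{L+K}K,\qquad\eta=\frac1{KLN}\le\frac1{72}.$$
Let $\mathcal M$ be the $N$-dimensional space of polynomials in $\mathbb Q[\mathbf X]$ of total degree at most $L$. The constants $C_1,C_2,\ldots$ depend only on $K$ and $n$. We may assume that $d\ge2$. Let $J$ be an integer which is sufficiently large in terms of $K$, $n$, $\alpha$ and $F$, and put $D=\lceil(1+\eta)J/N\rceil$.

(i) We first construct a nonzero polynomial
$$\Phi(x,\mathbf X)=\sum_{0\le i<D}\ \sum_{|\mathbf e|\le L}\lambda_{i,\mathbf e}\binom xi\mathbf X^{\mathbf e}\qquad(\lambda_{i,\mathbf e}\in\mathbb Z)$$
such that
$$\Phi(j,\mathbf H(j))=0\qquad\text{for }0\le j<J.\tag{3.4}$$
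These are $J$ equations in $DN\ge(1+\eta)J$ unknowns. After multiplication by $\operatorname{lcm}(1,\ldots,J)^{KL}$, their coefficients are integers bounded by $e^{C_1J}$. By Siegel's lemma we may take $|\lambda_{i,\mathbf e}|\le e^{C_2J}$.

(ii) Next we obtain a basis of $\mathcal M$ from $\Phi$. Let $V$ be the $\mathbb Q(x)$-span of $\Phi,\tau\Phi,\tau^2\Phi,\ldots$, and let $N'\le N$ be its dimension. Then $\tau V\subseteq V$, and the first $N'$ of these elements form a basis of $V$. Hence so do
$$\Phi_i=\big((x+1)\cdots(x+i)\big)^{KL}\tau^i\Phi\qquad(0\le i<N').$$
By (3.2), each $\Phi_i$ is a polynomial in $x$ and $\mathbf X$, of degree at most $D+KLN$ in $x$.

Form the $N'\times N$ matrix of coefficients of the $\Phi_i$ with respect to the monomials in $\mathbf X$. Let $W(x)$ be a nonzero minor of order $N'$. Then
$$\deg W\le N'(D+KLN).$$
By Lemma 3.1 we have $1\in V$, so Cramer's rule gives
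$$W(x)=\sum_{0\le i<N'}A_i(x)\Phi_i(x,\mathbf X)\qquad\text{with }A_i\in\mathbb Q[x].$$
Substitute $(x,\mathbf X)=(j,\mathbf H(j))$. By (3.3) and (3.4), we find that $W(j)=0$ for $0\le j<J-N$.

If $N'<N$, then $\deg W\le(1-1/N)(1+\eta)J+C_3$. As $\eta\le1/N$, this is less than $J-N$ for large $J$, which is impossible. So $N'=N$, and $W$ has at most $\eta J+C_4$ zeros outside $\mathbb Z$.

Put $T=\lceil\eta J+C_4\rceil+N$. Since $\alpha\notin\mathbb Z$, there is an integer $s$ with $0\le s\le T-N$ and $W(\alpha+s)\ne0$. Thus the polynomials $(\tau^i\Phi)(\alpha+s,\mathbf X)$, for $0\le i<N$, form a basis of $\mathcal M$. Define
$$\Psi_t(\mathbf X)=(\tau^t\Phi)(\alpha,\mathbf X)\qquad(0\le t\le T).$$
By (3.2),
$$\Psi_{s+i}(\mathbf X)=(\tau^i\Phi)\big(\alpha+s,\ \varepsilon^s\mathbf X+\mathbf c_s(\alpha)\big).$$
An invertible affine substitution preserves $\mathcal M$, so $\Psi_s,\ldots,\Psi_{s+N-1}$ also form a basis of $\mathcal M$.

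(iii) We now construct a nonzero integer $Z$ and estimate it. By (3.2) and Lemma 3.2(i),
$$\Psi_t^*=d^{2D}U_T^{KL}\Psi_t\in\mathbb Z[\mathbf X]\qquad(0\le t\le T).$$
For $i<D$ we have $\big|\binom{\alpha+t}i\big|\le2^{D+T+|\alpha|+1}$, and the coordinates of $\mathbf c_t(\alpha)$ are at most $d^KT$ in absolute value. By Lemma 3.2(ii) and the choice of $D$ and $T$, each nonzero coefficient of $\Psi_t^*$ has logarithmic absolute value at most
$$\Big(\frac{2(2+\eta)}N\log d+C_5\Big)J.\tag{3.5}$$

The polynomials $\mathbf X^{\mathbf e}F$ with $|\mathbf e|\le L-n$ are linearly independent elements of $\mathcal M$. Write their number as $N-N_0$. Then
$$\frac{N_0}N=1-\prod_{i=1}^K\Big(1-\frac n{L+i}\Big)\le\frac{nK}L=\frac18.$$
By (ii), we can complete them to a basis of $\mathcal M$ by adjoining $N_0$ of the $\Psi_t^*$. Let $Z$ be the determinant of the coefficient matrix of this basis. It is a nonzero integer. The coefficients of $F$ do not depend on $J$, so (3.5) gives
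$$\log|Z|\le(0.6\log d+C_6)J.\tag{3.6}$$

(iv) Let $\mathcal P$ be the set of primes $p>J$ with $\langle\alpha\rangle_p<J-T$. By Lemma 3.3, these primes are at most $dJ$, and
$$\sum_{p\in\mathcal P}\log p\ge\big((1-\eta)\log d-1-o(1)\big)J\ge(0.9\log d-1)J.\tag{3.7}$$

Let $p\in\mathcal P$ and $j=\langle\alpha\rangle_p$. For $0\le t\le T$, the coefficients of $\tau^t\Phi$ are polynomials in $x,(x+1)^{-1},\ldots,(x+t)^{-1}$ with $p$-integral coefficients, because $D\le J<p$. Moreover $0\le j\le j+t<J<p$ and $\alpha\equiv j\pmod p$. Therefore (3.3) and (3.4) give
$$\Psi_t(\mathbf H(j))\equiv(\tau^t\Phi)(j,\mathbf H(j))=0\pmod p.$$

If (3.1) fails for $p$, then all $N$ polynomials used to define $Z$ vanish at $\mathbf H(j)$ modulo $p$. Their coefficient matrix then annihilates the vector $(\mathbf H(j)^{\mathbf e})_{|\mathbf e|\le L}$ modulo $p$. One entry of this vector is $1$, so $p\mid Z$.

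It follows from (3.6) and (3.7) that the sum of $\log p$ over the primes $p\in\mathcal P$ satisfying (3.1) is at least
$$(0.3\log d-C_6-1)J.$$
Take $d_0=\exp(4C_6+8)$. For $d\ge d_0$ the last quantity is at least $J$. Hence at least $J/\log(dJ)$ primes $p\le dJ$ satisfy (3.1). This holds for every large $J$, and the theorem follows. $\square$

*Remark* 3.1. The plan of this proof is that of the Siegel–Shidlovskii method [Si, Sh], as applied to $G$-functions by Galochkin [G]. Here interpolation at the integers replaces Padé approximation, and the shift $\tau$ replaces differentiation. Lemma 3.3 takes the place of the smallness of the argument. A large denominator also helps in Beukers' irrationality results for $p$-adic Hurwitz zeta values [Be]. There the gain comes from a fixed prime dividing the denominator, while ours comes from the primes dividing the numbers $dj-a$.

## 4. Proofs of Theorems 1.2 and 1.3

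**Lemma 4.1.** *Let $k$ be a positive integer and $p>k+1$ a prime. Let $\alpha$ be $p$-integral, and put $j=\langle\alpha-1\rangle_p$. Then*
$$B_{p-k}(\alpha)-B_{p-k}\equiv-k\sum_{0<t\le j}\frac1{t^k}\pmod p.\tag{4.1}$$
*If $k\ge3$ is odd, then also*
$$E_{p-k}(\alpha)\equiv2\sum_{0<t\le j}\frac{(-1)^{j-t}}{t^{k-1}}\pmod p.\tag{4.2}$$

*Proof.* Put $s=p-k\ge2$. By the von Staudt–Clausen theorem, $B_s(x)-B_s$ has $p$-integral coefficients. Since $B_s(x+1)-B_s(x)=sx^{s-1}$ and $B_s(1)=B_s$, we have
$$B_s(\alpha)-B_s\equiv B_s(j+1)-B_s(1)=s\sum_{0<t\le j}t^{s-1}\pmod p.$$
Fermat's little theorem gives (4.1).

The coefficients of $E_s(x)$ lie in $\mathbb Z[1/2]$, and $E_s(x+1)+E_s(x)=2x^s$. If $k$ is odd, then $s$ is even and positive, so $E_s(1)=0$. Hence
$$E_s(\alpha)\equiv E_s(j+1)=2\sum_{0<t\le j}(-1)^{j-t}t^s\pmod p,$$
which gives (4.2). $\square$

*Proof of Theorem 1.2.* The numbers $\alpha$ and $\alpha-1$ have the same denominator. Apply Theorem 3.1 with $\varepsilon=-1$ and with $2K$ variables, at the point $\alpha-1$, to the nonzero polynomial
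$$F(2X_2,2X_4,\ldots,2X_{2K}).$$
By (4.2), condition (3.1) is the required one for all large $p$. $\square$

*Proof of Theorem 1.3.* Apply Theorem 3.1 with $\varepsilon=1$, at the point $\alpha-1$, to the nonzero polynomial
$$F(-X_1,-2X_2,\ldots,-KX_K),$$
and use (4.1). $\square$

*Remark* 4.1. The Euler numbers themselves correspond to $\alpha=1/2$, which lies outside the range of Theorem 1.2. For a fixed odd $k\ge5$, our arguments do not decide whether $p\nmid E_{p-k}$ for infinitely many $p$. Nor do they show that the Vandiver primes have density zero, as the computations in [BHMT] suggest.
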